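\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newcommand{\cG}{\mathcal G}
\newcommand{\fF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}

\title{\bf Minimal spanning forests and the upper-critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

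\begin{abstract}
We consider the minimal spanning forest associated to long-range percolation with kernel $\|x-y\|^{-d-\alpha}$, on the $d$-dimensional hierarchical lattice with $0<\alpha<d$ and on $\Z^d$ with $0<\alpha<1$. We prove that, almost surely,
\[
\#\{\text{trees of the forest}\}=\begin{cases}1& d\leq 3\alpha\\ \infty & d>3\alpha.\end{cases}
\]
The transition therefore occurs exactly at the upper-critical dimension of percolation. At $d=3\alpha$ the answer is decided by the logarithmic correction to the critical volume tail computed by Hutchcroft.
The high-dimensional part of the proof needs only an upper bound on the critical two-point function, and applies to short-range models as well: the minimal spanning forest of the nearest-neighbour lattice $\Z^d$ has infinitely many trees for every $d\geq 11$, and that of a sufficiently spread-out lattice has infinitely many trees for every $d>6$. This proves the conjecture of Newman and Stein (1994) that the forest is disconnected in high dimensions. It also shows, as predicted by Jackson and Read (2010), that disconnection occurs below eight dimensions.
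\end{abstract}

\tableofcontents

\section{Introduction}

The upper-critical dimension of a model is defined by a change in quantitative behaviour: above it the critical exponents are those of mean-field theory, and below it they are not. Sometimes the same dimension also marks a change that can be seen without measuring any exponent. The best known example is Pemantle's theorem \cite{Pem} that the uniform spanning forest of $\Z^d$ is a single tree when $d\leq 4$ and has infinitely many trees when $d>4$.

For Bernoulli percolation the corresponding object is the \emph{minimal spanning forest}, obtained by giving the edges independent continuous weights and deleting the heaviest edge of every cycle. It is a single tree on $\Z^2$ \cite{CCN,AM}, by an argument that uses planarity. Newman and Stein \cite{NS94,NS96} showed that the ground states of their highly disordered spin glass correspond to choices of a sign for each tree. They conjectured that the forest is connected below eight dimensions and has infinitely many trees above eight dimensions. Jackson and Read \cite{JR} later argued that the threshold should be six, the upper-critical dimension of percolation. The general theory of these forests is developed in \cite{Alex,LPS}, where the number of trees in $\Z^d$ is left open for every $d\geq 3$.

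There are two obstacles. First, the trees are built by \emph{invasion percolation}, which is neither a monotone nor a local function of the weights, and which uses supercritical edges at every scale. This is an obstacle even in high dimensions, where the critical model is well understood. Second, at and below the upper-critical dimension there was until recently no non-planar model whose critical clusters were understood at all precisely. Hutchcroft \cite{HVol} removed the second obstacle for hierarchical percolation by determining the critical volume tail up to constants in every dimension, and later extended this to long-range percolation on $\Z^d$ \cite{HII,HIII}. One of the hopes expressed in \cite{HVol} is that the study of the hierarchical model will lead to new theorems about Euclidean models, and eventually about nearest-neighbour ones.

In this paper we deal with the first obstacle. We show that invasion percolation can be controlled using critical and subcritical estimates as the only quantitative input. This locates the connectivity transition exactly for hierarchical percolation, and for long-range percolation on $\Z^d$ with $\alpha<1$. It also proves disconnectedness for the nearest-neighbour model in high dimensions.

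\subsection{The model}

Let $\Gamma$ be either $\Z^d$, with the Euclidean norm, or the \textbf{hierarchical lattice} $\bbH^d_L=\bigoplus_{i\geq 1}(\Z/L\Z)^d$, where $L\geq 2$, with $\|0\|=0$ and $\|x\|=L^{\max\{i:x_i\neq 0\}}$ for $x\neq 0$. A \textbf{kernel} is a summable function $J:\Gamma\to[0,\infty)$ with $J(0)=0$ and $J(x)=J(-x)$ whose support generates $\Gamma$. An \textbf{edge} is a pair $e=\{x,y\}$ with $J_e:=J(x-y)>0$. We give the edges independent \textbf{weights} $U_e$, where $U_e$ is exponential of rate $J_e$. Then
\[
\omega_\beta=\{e:U_e\leq \beta\}
\]
is Bernoulli percolation with edge probabilities $1-e^{-\beta J_e}$. Its components are called \textbf{$\beta$-clusters}. We assume that the critical parameter $\beta_c$ is finite, as it is in all our examples. We write $K(x)$ for the $\beta_c$-cluster of $x$, and set $K=K(0)$ and $\tau(x)=\P(x\in K)$.

The \textbf{minimal spanning forest} $\fF$ is the set of edges $e$ for which there is a finite set $W\subset\Gamma$ such that $e$ is the lightest edge with exactly one endpoint in $W$. This is the wired forest of \cite{LPS}. By uniqueness of the infinite cluster it agrees almost surely with the forest obtained by deleting the heaviest edge of every cycle. It depends only on the order of the weights. Thus, when $J$ is the indicator function of the unit vectors, $\fF$ is the usual minimal spanning forest of the nearest-neighbour lattice. The \textbf{spread-out lattice} of range $R$ corresponds to $J(x)=\one(0<\|x\|_\infty\leq R)$.

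\medskip
\noindent\textbf{Asymptotic notation.} The symbols $\preceq$, $\succeq$ and $\asymp$ denote relations that hold up to positive constant factors. These constants, and those called $c$ and $C$, depend only on $\Gamma$ and $J$ unless we say otherwise.

\subsection{Results}

\noindent\textbf{Long-range models.} Our first theorem covers the low, critical and high dimensions.

\begin{thm}\label{thm:long}
Suppose either that $\Gamma=\bbH^d_L$ and $0<\alpha<d$, or that $\Gamma=\Z^d$ and $0<\alpha<1$. Let $J(x)=\|x\|^{-d-\alpha}$ for $x\neq 0$. Then $\fF$ is almost surely connected if $d\leq 3\alpha$, and almost surely has infinitely many components if $d>3\alpha$.
\end{thm}

No parameter is required to be large or small. For example, for $0<\alpha<1$ the forest on $\Z$ is connected if and only if $\alpha\geq 1/3$.

\begin{remark}
The proof of connectivity ends by showing that a certain sum over scales $n$ diverges. When $d=3\alpha$, a volume tail $\P(|K|\geq m)\asymp m^{-1/2}(\log m)^{a}$ would make this sum $\sum_n n^{-4a}$. The exponent found in \cite{HVol,HIII} is $a=1/4$, the largest value for which the sum diverges. We therefore need the exact order of the logarithmic correction.
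\end{remark}

\noindent\textbf{Short-range models.} The second half of Theorem~\ref{thm:long} is a case of the following criterion.

\begin{thm}\label{thm:criterion}
Let $J$ be a kernel on $\Z^d$ or $\bbH^d_L$. If $\tau(x)\preceq (1+\|x\|)^{-s}$ for some $s>2d/3$, then $\fF$ almost surely has infinitely many components.
\end{thm}

The bound $\tau(x)\preceq(1+\|x\|)^{-(d-2)}$ holds for the nearest-neighbour lattice when $d\geq 11$ \cite{Hara,FH}, and for spread-out lattices of sufficiently large range when $d>6$ \cite{HHS}. Since $d-2>2d/3$ exactly when $d>6$, we obtain the following theorem.

\begin{thm}\label{thm:short}
The minimal spanning forest of the nearest-neighbour lattice $\Z^d$ almost surely has infinitely many components for every $d\geq 11$. For every $d>6$, the same holds for all spread-out lattices of sufficiently large range.
\end{thm}

By the correspondence of \cite{NS96}, the highly disordered spin glass on $\Z^d$ therefore has uncountably many ground states when $d\geq 11$. We do not know of an earlier proof that the forest of $\Z^d$ is disconnected for some $d$. The nearest-neighbour problem for $3\leq d\leq 10$ is not settled here.

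\begin{remark}
The following heuristic explains the difference between six and eight. In high dimensions an invasion that has reached distance $r$ has volume $V\approx r^4$, so two such invasions touch in about $r^{8-d}$ places. They merge only if one of them crosses an edge at which they touch. At volume $V$ an invasion accepts weights only up to about $\beta_c+V^{-1/2}$, so the expected number of usable contacts is $r^{6-d}$. For long-range models the two quantities are $r^{4\alpha-d}$ and $r^{3\alpha-d}$.
\end{remark}

\subsection{Organization and proof overview}

\begin{enumerate}
\item In Section~\ref{sec:invasion} we recall that two vertices lie in the same tree exactly when their invasions intersect. We also state the known estimates that we use.

\item In Section~\ref{sec:high} we prove Theorem~\ref{thm:criterion}. The main step is to show that an invasion started in a large critical cluster uses only edges lighter than $\beta_c+V^{-1/2+\delta}$ once it has volume $V$. This is proved by induction on $V$. The induction hypothesis bounds the number of critical clusters invaded so far, which forces the invaded set to have nearly maximal capacity. A set of large capacity has so many exits that it is unlikely to need a heavy one. We then show that two invasions with this property rarely meet.

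\item In Section~\ref{sec:low} we prove connectivity for $d\leq 3\alpha$. A short argument with the Harris inequality shows that small clusters contribute little to the truncated susceptibility, uniformly in $\beta\geq\beta_c$. We deduce that an invasion accumulates the volume of a large critical cluster at each scale. Two invasions can then be joined by inserting two long edges, at a cost that is not summable over scales. No near-critical exponent has to be known, or even to exist.

\item In Section~\ref{sec:closing} we list some open problems.
\end{enumerate}
Sections~\ref{sec:high} and~\ref{sec:low} can be read independently of each other.

\section{Invasion percolation and critical estimates}\label{sec:invasion}

\subsection{The invasion and its Markov properties}

Fix $x\in\Gamma$ and put $x_1=x$. Given $I_t(x)=\{x_1,\ldots,x_t\}$, choose the lightest edge leaving $I_t(x)$ and let $x_{t+1}$ be its outer endpoint. This edge exists because $J$ is summable. The chosen edges form the \textbf{invasion tree}, whose vertex set is $I(x)=\bigcup_t I_t(x)$. We call $t$ the \textbf{rank} of $x_t$. The next lemma is standard \cite{NS96,LPS}; we include the proof since our graphs need not be locally finite.

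\begin{lemma}\label{lem:trees}
Two vertices $x$ and $y$ lie in the same component of $\fF$ if and only if $I(x)\cap I(y)\neq\emptyset$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:trees}]
Invasion trees are contained in $\fF$, which gives one implication. For the other it suffices to show that $I(u)$ and $I(v)$ differ by a finite set whenever $e=\{u,v\}\in\fF$. Let $C_u$ and $C_v$ be the clusters of $u$ and $v$ formed by the edges lighter than $e$. They are distinct, and one of them, say $C_u$, is finite. The invasion from $u$ fills $C_u$ and then crosses $e$. If $C_v$ is infinite then $I(u)=C_u\cup I(v)$. Otherwise both invasions are equal to $C_u\cup C_v$ at some time, and they agree from then on.
\end{proof}

In all the models we consider, critical clusters are almost surely finite. The invasion therefore absorbs them one at a time, and $I(x)$ is the union of a sequence of critical clusters $K^1=K(x),K^2,\ldots$. Write $S_k=K^1\cup\cdots\cup K^k$. For $k\geq 2$, the cluster $K^k$ is entered at a vertex $r_k$, its \textbf{root}, through an edge of weight $\beta_c+\eps_k$. In general we call $U_e-\beta_c$ the \textbf{level} of $e$.

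We explore the invasion in two ways. In both, the information revealed consists of separate constraints on individual weights, so the weights remain conditionally independent.

\begin{itemize}
\item[(M1)] \emph{Vertex by vertex.} Given the history up to the choice of $x_t$, the edges not touching $I_{t-1}(x)$ have their original law. If we first condition on the weights of a deterministic set of edges, this remains true for the other edges.
\item[(M2)] \emph{Cluster by cluster.} We reveal alternately a critical cluster, with its open edges, and the next edge crossed, with its level. The edges not touching the explored set have their original law. In particular, given the history up to the choice of $r_k$, the cluster $K^k$ is distributed as the cluster of $r_k$ in critical percolation on $\Gamma\setminus S_{k-1}$. Every uncrossed edge leaving the explored set has an exponential weight conditioned to exceed a known value, and so has density at most $J_e$.
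\end{itemize}

Property (M2) also holds for two invasions explored together, in any adapted order, for as long as they are disjoint. The density bound then applies to the edges between the two explored sets as well.

A \textbf{ghost field} $\cG$ of intensity $h>0$ contains each vertex with probability $1-e^{-h}$, independently of everything else. We write $M(\beta,h)$ for the probability that the $\beta$-cluster of the origin meets $\cG$. For each $h>0$ this is a continuous increasing function of $\beta$.

\subsection{Known estimates}

We use the Harris and BK inequalities \cite{Grimmett}. We also use the extension of the BK inequality to events that are intersections of an increasing and a decreasing event \cite{BF}. Our other inputs are the following three theorems.

\begin{thm}\label{thm:input}
In the setting of Theorem~\ref{thm:long} we have $\tau(x)\asymp(1+\|x\|)^{-d+\alpha}$. Moreover, for $m\geq 2$,
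\begin{equation}\label{eq:tail}
\P(|K|\geq m)\asymp\begin{cases} m^{-(d-\alpha)/(d+\alpha)} & d<3\alpha\\ m^{-1/2}(\log m)^{1/4} & d=3\alpha.\end{cases}
\end{equation}
\end{thm}

The two-point estimate is proved in \cite{HTwo} for $\bbH^d_L$ and in \cite{HPoint} for $\Z^d$. The tail estimate is proved in \cite{HVol} for $\bbH^d_L$ and in \cite{HII,HIII} for $\Z^d$. Since $d-\alpha>2d/3$ when $d>3\alpha$, Theorem~\ref{thm:criterion} implies the second half of Theorem~\ref{thm:long}.

\begin{thm}[\cite{AN,BA,HTri}]\label{thm:triangle}
If $\tau*\tau*\tau(0)<\infty$, then $\P(|K|\geq m)\asymp m^{-1/2}$ for $m\geq 1$, and the expected volume of the $\beta$-cluster of the origin is $O((\beta_c-\beta)^{-1})$ for $\beta<\beta_c$.
\end{thm}

\begin{thm}[Universal tightness {\cite{HPow}}; see {\cite[Section 3]{HVol}}]\label{thm:tight}
There is a universal constant $C$ such that the largest cluster $K_{\max}$ of Bernoulli percolation on any finite weighted graph satisfies $\E[|K_{\max}|^2]^{1/2}\leq C\,\E|K_{\max}|$.
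\end{thm}

\section{High dimensions}\label{sec:high}

In this section we prove Theorem~\ref{thm:criterion}. Put
\[
G(x)=(1+\|x\|)^{-s}\qquad\text{and}\qquad G_A(u)=\sum_{a\in A}G(u-a),
\]
so that $\tau\preceq G$. Since $s>2d/3$, we can fix $p\in(1,3/2)$ with $G\in\ell^p(\Gamma)$. We set
\[
\gamma=\frac3p-2\in(0,1)\qquad\text{and}\qquad\delta=\frac{\gamma}{24}.
\]
Young's inequality gives
\begin{equation}\label{eq:Young}
G^{*2}\in\ell^3(\Gamma)\qquad\text{and}\qquad G^{*3}\in\ell^{1/\gamma}(\Gamma)\subseteq\ell^\infty(\Gamma).
\end{equation}
In particular Theorem~\ref{thm:triangle} applies. In this section ``open'' means open in $\omega_{\beta_c}$.

\subsection{Three estimates on critical clusters}

For $\ell\geq 1$, let $\tau_\ell(z)$ be the probability that $0$ and $z$ are joined by an open path of length at most $\ell$. Let $g_\ell(z)$ be the probability that they are joined by an open self-avoiding path of length at least $\ell$. Both events are increasing, so these functions also bound the corresponding probabilities in any subgraph.

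\begin{lemma}\label{lem:paths}
We have $\|\tau_\ell\|_1\preceq\ell$, $\|g_\ell\|_\infty\preceq\ell^{-2-\gamma}$, and $\|g_\ell*G\|_\infty\preceq\ell^{-1-\gamma}$ for every $\ell\geq 1$.
\end{lemma}

The first bound is due to Kozma and Nachmias \cite{KN}, and we follow the proof of Sapozhnikov \cite{Sap}.

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Let $\beta=(1-1/(2\ell))\beta_c$. Given $\omega_{\beta_c}$, each open edge belongs to $\omega_\beta$ with probability at least $1-1/(2\ell)$. A given open path of length at most $\ell$ therefore lies in $\omega_\beta$ with probability at least $1/2$. The first bound follows from Theorem~\ref{thm:triangle}.

A self-avoiding path of length at least $\ell$ can be cut at $j$ ordered points, all within $\ell$ steps of its start, in at least $\ell^j/j!$ ways. By the BK inequality $g_\ell\leq j!\,\ell^{-j}\,\tau_\ell^{*j}*\tau$. Taking $j=3$ and $j=2$ gives
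\[
\|g_\ell\|_\infty\preceq\ell^{-3}\|\tau_\ell*G^{*3}\|_\infty\qquad\text{and}\qquad\|g_\ell*G\|_\infty\preceq\ell^{-2}\|\tau_\ell*G^{*3}\|_\infty.
\]
By H\"older's inequality, \eqref{eq:Young}, and the bound $\tau_\ell\leq 1$,
\[
\|\tau_\ell*G^{*3}\|_\infty\preceq\|\tau_\ell\|_{1/(1-\gamma)}\leq\|\tau_\ell\|_1^{1-\gamma}\preceq\ell^{1-\gamma}.\qedhere
\]
\end{proof}

The next lemma says that a critical cluster has bounded potential at most of its points.

\begin{lemma}\label{lem:crowd}
Let $S\subset\Gamma$, let $v\notin S$, and let $A$ be the cluster of $v$ in critical percolation on $\Gamma\setminus S$. Then for every $m\geq 1$,
\[
\E\Bigl[\one(|A|\leq m)\sum_{u\in A}G_A(u)^2\Bigr]\preceq\sqrt m.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:crowd}]
The expectation equals
\[
\sum_{u,a,b}G(u-a)G(u-b)\,\P(u,a,b\in A,\ |A|\leq m).
\]
As in the tree-graph inequalities \cite{AN}, if $u,a,b\in A$ then there are vertices $w,z$ and an ordering $(u_1,u_2,u_3)$ of $(u,a,b)$ such that the connections
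\[
v\lr w,\qquad w\lr u_1,\qquad w\lr z,\qquad z\lr u_2,\qquad z\lr u_3
\]
occur along edge-disjoint paths. The event $\{|A|\leq m\}$ is witnessed by closed edges. By \cite{BF}, the probability that it occurs together with these disjoint connections is at most
\[
\P(w\in A,\ |A|\leq m)\,\tau(w-u_1)\tau(w-z)\tau(z-u_2)\tau(z-u_3).
\]
Fix $w$, multiply the last four factors by $G(u-a)G(u-b)$, and sum over $z,u,a,b$. By translation invariance we may instead fix $u=0$ and sum over $w,z,a,b$. Up to a constant the result is at most
\[
\sum_z G^{*2}(z)^3\quad\text{if $u_1=u$,}\qquad\text{and}\qquad\sum_z G(z)G^{*2}(z)G^{*3}(z)\leq\|G^{*3}\|_\infty^2\quad\text{otherwise.}
\]
Both are finite by \eqref{eq:Young}. The remaining sum over $w$ is $\E[|A|\one(|A|\leq m)]\leq\E[|K|\wedge m]\preceq\sqrt m$.
\end{proof}

For a finite set $S$ and a ghost field of intensity $h$, define
\[
\Phi_h(S)=\sum_{u\in S}\sum_{v\notin S}J(u-v)\,\P(v\text{ is joined to }\cG\text{ by an open path in }\Gamma\setminus S).
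\]
This measures the rate at which extra edges would connect $S$ to $\cG$. We bound it below in terms of the energy of an arbitrary subset of $S$.

\begin{lemma}\label{lem:escape}
Let $\emptyset\neq A\subseteq S$ be finite and suppose that $\sum_{u\in A}G_A(u)\leq\Theta|A|$. Then for every $0<h\leq 1$,
\[
h|S|+\Phi_h(S)\succeq\sqrt h\,\frac{|A|}{\Theta}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:escape}]
The set $A'=\{u\in A:G_A(u)\leq 2\Theta\}$ has at least $|A|/2$ elements. Given $u\in\Gamma$, let $u'$ be a point of $A'$ nearest to $u$. Then $\|u'-a\|\leq 2\|u-a\|$ for all $a\in A'$, so that
\begin{equation}\label{eq:maxprinciple}
G_{A'}(u)\leq 2^sG_{A'}(u')\preceq\Theta\qquad\text{for every }u\in\Gamma.
\end{equation}
Let $w\in A'$. Decompose an open self-avoiding path from $w$ to $\cG$ at its last vertex $u$ in $S$. The BK inequality gives
\[
M(\beta_c,h)\leq\sum_{u\in S}\tau(w-u)\Bigl[h+\beta_c\sum_{v\notin S}J(u-v)\P(v\lr\cG\text{ in }\Gamma\setminus S)\Bigr].
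\]
The left side is at least $c\sqrt h$ by Theorem~\ref{thm:triangle}. Sum over $w\in A'$ and apply \eqref{eq:maxprinciple}.
\end{proof}

\subsection{The levels used by the invasion}

Let $V_0$ be a large parameter. Implicit constants do not depend on $V_0$.

\begin{defn}
A vertex $x$ is \textbf{regular} if its invasion satisfies
\begin{itemize}
\item[(R1)] $V_0\leq|S_1|\leq V_0^{1+4\delta}$,
\item[(R2)] $\eps_{k+1}\leq|S_k|^{-1/2+\delta}$ for every $k\geq 1$, and
\item[(R3)] $|S_{k+1}|\leq|S_k|^{1+4\delta}$ for every $k\geq 1$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:regular}
We have $\P(x\text{ is regular}\mid|K(x)|\geq V_0)\to 1$ as $V_0\to\infty$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Write $\P^*$ and $\E^*$ for the conditional law and expectation. The conditioning concerns only $K^1$, so (M2) still applies from the time $K^1$ is revealed. By Theorem~\ref{thm:triangle}, (R1) fails with probability $O(V_0^{-2\delta})$. Fix $V\in\{V_0,2V_0,4V_0,\ldots\}$.

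\medskip
\noindent\emph{Step 1: counting clusters.} Call an index $k\geq 2$ \textbf{active} if $|S_{k-1}|<2V$ and $\eps_j\leq|S_{j-1}|^{-1/2+\delta}$ for all $2\leq j\leq k$. This is decided before $K^k$ is revealed. If $k$ is active, then for some $j<k$ the edge entering $K^k$ goes from $K^j$ to $\Gamma\setminus S_j$ and has level at most $|S_j|^{-1/2+\delta}$. By (M2),
\begin{equation}\label{eq:active}
\E^*\#\{\text{active indices}\}\preceq\E^*\sum_{j:|S_j|<2V}|K^j|\,|S_j|^{-1/2+\delta}\leq\sum_{t<2V}t^{-1/2+\delta}\preceq V^{1/2+\delta}.
\end{equation}
Suppose that (R2) holds and that (R3) fails at some $k$ with $V\leq|S_k|<2V$. Then $k+1$ is active and $|K^{k+1}|\succeq V^{1+4\delta}$. By \eqref{eq:active}, (M2) and Theorem~\ref{thm:triangle}, this has probability $O(V^{1/2+\delta}V^{-1/2-2\delta})=O(V^{-\delta})$.

Let $\kappa$ be the first $k$ for which $\eps_{k+1}>|S_k|^{-1/2+\delta}$, and let $F=\{\kappa<\infty,\ V\leq|S_\kappa|<2V\}$. It remains to prove that
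\begin{equation}\label{eq:goalF}
\P^*(F)\preceq V^{-\delta/3},
\end{equation}
since we may then sum over $V$. Note that on $F$ the indices $2,\ldots,\kappa$ are all active.

\medskip
\noindent\emph{Step 2: finding a subset of small energy.} Put $\ell=V^{1/2-2\delta}$. Consider the clusters $K^k$ of size less than $2V$ such that $k=1$ or $k$ is active. Call a vertex $u$ of such a cluster \textbf{bad} if one of the following holds:
\begin{enumerate}
\item[(a)] $G_{K^k}(u)>V^{2\delta/3}$;
\item[(b)] $k\geq 2$ and $u$ is joined to $r_k$ by an open path of length at most $\ell$;
\item[(c)] $k\geq 2$, (b) fails, and $G_{S_{k-1}}(u)>1$.
\end{enumerate}
We bound the expected number of bad vertices in each cluster of active index using (M2) and Lemmas~\ref{lem:paths} and~\ref{lem:crowd}, and multiply by \eqref{eq:active}. Up to constants, the three types contribute at most
\begin{align*}
\text{(a)}\quad& V^{1/2+\delta}\cdot V^{1/2}V^{-4\delta/3}=V^{1-\delta/3},\\
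\text{(b)}\quad& V^{1/2+\delta}\cdot\|\tau_\ell\|_1\preceq V^{1-\delta},\\
\text{(c)}\quad& V^{1/2+\delta}\cdot V\|g_\ell*G\|_\infty\preceq V^{1+5\delta-\gamma/2}\leq V^{1-\delta}.
\end{align*}
For $K^1$ we apply Lemma~\ref{lem:crowd} and divide by $\P(|K|\geq V_0)\succeq V^{-1/2}$, which contributes $O(V^{1-4\delta/3})$. By Markov's inequality there are at most $V/2$ bad vertices, except on an event of probability $O(V^{-\delta/3})$.

Suppose that $F$ holds and that there are at most $V/2$ bad vertices. Let $A$ be the set of vertices of $S_\kappa$ that are not bad. Then $|A|\geq V/2$ and
\[
\sum_{u\in A}G_A(u)\leq\sum_{k=1}^\kappa\sum_{u\in A\cap K^k}\bigl[G_{K^k}(u)+2G_{S_{k-1}}(u)\bigr]\leq(V^{2\delta/3}+2)|A|,
\]
where $S_0=\emptyset$. If $V_0$ is large, Lemma~\ref{lem:escape} with $h=1/V$ gives
\begin{equation}\label{eq:Phi}
\Phi_{1/V}(S_\kappa)\geq cV^{1/2-2\delta/3}.
\end{equation}

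\medskip
\noindent\emph{Step 3: a set with many exits is rarely trapped.} Let $F'$ be the event that $F$ and \eqref{eq:Phi} both hold. Take a ghost field of intensity $1/V$. For an oriented edge $e=(u,v)$ let
\[
F_e=F'\cap\{S_\kappa\cap\cG=\emptyset,\ u\in S_\kappa,\ v\notin S_\kappa,\ K(v)\cap\cG\neq\emptyset\}.
\]
The event $F'$ is decided once $\eps_{\kappa+1}$ has been revealed. By (M2) and \eqref{eq:Phi},
\begin{equation}\label{eq:sumFe}
\sum_eJ_e\,\P^*(F_e)\geq e^{-2}\,\E^*\bigl[\Phi_{1/V}(S_\kappa)\one_{F'}\bigr]\succeq V^{1/2-2\delta/3}\,\P^*(F').
\end{equation}
Put $\eps=(2V)^{-1/2+\delta}$. On $F_e$, every edge leaving $S_\kappa$ has level greater than $\eps$. Replace $U_e$ by an independent copy, which lies in $(\beta_c,\beta_c+\eps]$ with probability at least $c\eps J_e$. If this happens and $F_e$ held, then $\omega_{\beta_c}$ is unchanged. The new invasion agrees with the old one until it crosses $e$, which it does before leaving $S_\kappa$ in any other way. In the new configuration, therefore, $|K(x)|\geq V_0$ and $e$ is the edge through which the invasion first enters a critical cluster meeting $\cG$.

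The new configuration has law $\P$, and the events just described are disjoint for distinct $e$. Since $\P^*(F_e)=\P(F_e,\,|K(x)|\geq V_0)/\P(|K(x)|\geq V_0)$, it follows that $\eps\sum_eJ_e\P^*(F_e)\preceq 1$. Comparing with \eqref{eq:sumFe} gives $\P^*(F')\preceq V^{-\delta/3}$. Together with Step 2 this proves \eqref{eq:goalF}.
\end{proof}

\subsection{Regular invasions rarely meet}

\begin{prop}\label{prop:avoid}
If $V_0$ is sufficiently large then
\[
\limsup_{\|x-y\|\to\infty}\P\bigl(x\text{ and }y\text{ are regular and }I(x)\cap I(y)\neq\emptyset\bigr)\preceq V_0^{-\delta}\,\P(|K|\geq V_0)^2.
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:avoid}]
We have $\P(K(x)=K(y))\to 0$. By the BK inequality, the probability that these two clusters are distinct and both satisfy (R1) is at most $\P(|K|\geq V_0)^2$. Condition on two such clusters.

Explore the two invasions together, cluster by cluster. At step $i\geq 1$ we extend the invasion whose volume is currently smaller, breaking ties in a fixed way, and we call this volume $W_i$. We stop as soon as (R2) or (R3) is violated. We also stop if the edge chosen satisfies (R2) and leads into the explored set of the other invasion; we call this a \textbf{collision}. If $x$ and $y$ are regular and their invasions intersect, then a collision occurs.

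Put $W_0=V_0$ and $\bar\eps_i=W_i^{-1/2+\delta}$. We record three facts.
\begin{enumerate}
\item[(i)] The sequence $W_i$ is non-decreasing. Hence, if there is a collision, all edges crossed at or after step $i$ have level at most $\bar\eps_i$.
\item[(ii)] At the start of step $i$, the larger invasion has volume at most $W_i^{1+4\delta}$. Indeed, either it has never been extended, or it had volume at most $W_i$ just before its last extension.
\item[(iii)] The expected number of clusters revealed at steps with $W_i<2V$ is $O(V^{1/2+\delta})$, by the proof of \eqref{eq:active}.
\end{enumerate}

Suppose that a collision occurs along the edge $f$. Tracing entry edges backwards from the two endpoints of $f$ gives two lines of critical clusters, one starting at $K(x)$ and one at $K(y)$. Along each line the clusters were revealed in order. Every cluster on a line has an \textbf{exit}, namely the vertex at which the next entry edge, or $f$, is attached. Put $\ell(\eps)=\eps^{-1+\delta}$. Call a non-initial cluster on a line \textbf{short} if its root is joined to its exit by an open path of length at most $\ell(\eps)$, where $\eps$ is the level of its entry edge. Call it \textbf{long} otherwise.

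Define
\[
Q=J*\int_0^{\bar\eps_0}\tau_{\ell(\eps)}\,d\eps\qquad\text{and}\qquad H=J*\sum_{a,b\geq 0}Q^{*(a+b)}.
\]
Lemma~\ref{lem:paths} gives $\|Q\|_1\preceq\bar\eps_0^{\,\delta}$. If $V_0$ is large then $\|Q\|_1\leq 1/2$, and so $\|H\|_1\preceq 1$.

Let $i$ be the last step at which a long cluster on either line was revealed, with $i=0$ if there is no long cluster. On each line take the last cluster revealed by the end of step $i$, and let $z$ and $w$ be the exits of these two clusters. Then $z$ and $w$ are joined by a chain of the following form: some number $a\geq 0$ of links starting from $z$, some number $b\geq 0$ of links starting from $w$, and an edge of level in $(0,\bar\eps_i]$ joining the two ends. Here a \emph{link} is an edge of some level $\eps\in(0,\bar\eps_0]$ followed by an open path of length at most $\ell(\eps)$. The open paths are disjoint from each other and from the set explored by the end of step $i$. The $a+b+1$ connecting edges are distinct and have not been crossed by then.

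For fixed $i$, $z$ and $w$, condition on the exploration up to the end of step $i$. Take a union bound over the connecting edges, integrate over their levels using the density bound in (M2), and apply the BK inequality to the open paths. This shows that such a chain exists with conditional probability at most
\begin{equation}\label{eq:chain}
\bar\eps_i\,H(z-w).
\end{equation}

The case $i=0$ thus contributes at most $1\wedge\sum_{z\in K(x),w\in K(y)}H(z-w)$. Since critical clusters are finite and $H$ is summable, the expectation of this quantity tends to zero as $\|x-y\|\to\infty$.

If $i\geq 1$, one of the two vertices, say $z$, is the exit of the long cluster revealed at step $i$. It is joined to the root by an open self-avoiding path of length at least $\ell(\bar\eps_i)$. Given the history up to the choice of that root, this has probability $O(\ell(\bar\eps_i)^{-2-\gamma})$ for each $z$, by Lemma~\ref{lem:paths}. The vertex $w$ lies in the explored set of the other invasion. We sum \eqref{eq:chain} over $z$ and then over $w$, using (ii). By (iii), the steps with $V\leq W_i<2V$ contribute in total at most a constant times
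\[
V^{1/2+\delta}\cdot V^{1+4\delta}\cdot V^{-1/2+\delta}\cdot V^{-(1/2-\delta)(1-\delta)(2+\gamma)}\leq V^{11\delta-\gamma/2}=V^{-\delta}.
\]
Summing over $V=V_0,2V_0,\ldots$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By ergodicity the number of components of $\fF$ is almost surely constant. Suppose that it equals $r<\infty$. Let $\varrho$ be the probability that a given vertex is regular, and let $\Lambda\subset\Gamma$ be finite. By the Cauchy--Schwarz inequality, the expected number of ordered pairs of regular vertices of $\Lambda$ lying in the same component is at least $\varrho^2|\Lambda|^2/r$. Letting $|\Lambda|\to\infty$ and using Lemma~\ref{lem:trees} and Proposition~\ref{prop:avoid}, we obtain
\[
\varrho^2/r\preceq V_0^{-\delta}\,\P(|K|\geq V_0)^2.
\]
For large $V_0$ this contradicts Proposition~\ref{prop:regular}.
\end{proof}

\section{Low dimensions and the critical dimension}\label{sec:low}

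In this section we work in the setting of Theorem~\ref{thm:long} with $d\leq 3\alpha$, and prove that $\fF$ is connected.

On $\bbH^d_L$, an \textbf{$n$-block} is a ball of radius $L^n$. On $\Z^d$ we put $L=2$, and an $n$-block is a cube of the form $2^nz+\{0,\ldots,2^n-1\}^d$. In both cases the $n$-blocks partition $\Gamma$, each has $L^{dn}$ vertices, and $J(u-v)\succeq L^{-(d+\alpha)n}$ for distinct $u,v$ in the same $n$-block.

For $R\geq 1$, let $\pi_R(u,v)$ be the probability that $\|u\|\leq r<\|v\|$ when $r$ is uniform on $[R,2R]$. Then
\begin{equation}\label{eq:pi}
\sum_v\pi_R(u,v)J(u-v)\preceq R^{-\alpha}\qquad\text{for every }u\in\Gamma.
\end{equation}
On $\bbH^d_L$ this holds because $\pi_R(u,v)>0$ forces $\|u-v\|>R$. On $\Z^d$ it holds because $\pi_R(u,v)\leq 1\wedge(\|u-v\|/R)$ and $\alpha<1$. The device of averaging over the radius is taken from B\"aumler and Berger \cite{BB}.

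\subsection{Large clusters inside a block}

Let $K_n^\beta(u)$ be the cluster of $u$ in the restriction of $\omega_\beta$ to the $n$-block of $u$. With $u$ uniform in a fixed $n$-block, define
\[
f_n(\beta,m)=\E\bigl[|K_n^\beta(u)|\wedge m\bigr]\qquad\text{and}\qquad p_n(\beta,m)=\P\bigl(|K_n^\beta(u)|\geq m\bigr).
\]
The function $f_n(\beta,\cdot)$ is concave and increasing, so changing $m$ by a bounded factor changes it by a bounded factor. Our first lemma is a form of the ghost-field inequality used in \cite[Section 5.2]{HVol}.

\begin{lemma}\label{lem:exit}
Let $\beta\leq 2\beta_c$, let $h>0$, let $n$ be large, and put $b=h+L^{-\alpha n}M(\beta,h)$. Then $M(\beta,h)\preceq b\,f_n(\beta,1/b)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:exit}]
Write $M=M(\beta,h)$, and let $A_r$ be the cluster of the origin in the restriction of $\omega_\beta$ to the ball of radius $r$. Suppose that the origin is connected to $\cG$. Then either $A_r$ meets $\cG$, or an edge of $\omega_\beta$ joins $A_r$ to a vertex outside the ball that is connected to $\cG$ off $A_r$. Conditioning on $A_r$ gives
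\[
M\leq\E\Bigl[1\wedge\Bigl(h|A_r|+\beta M\sum_{u\in A_r}\sum_{\|v\|>r}J(u-v)\Bigr)\Bigr].
\]
Average over $r\in[R,2R]$, where $R$ is a small constant multiple of $L^n$. Jensen's inequality and \eqref{eq:pi} give $M\preceq\E[1\wedge b|A_{2R}|]$. A positive proportion of the vertices of an $n$-block are centres of balls of radius $2R$ contained in that block, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:PZ}
Let $X$ be the number of vertices $u$ in a given $n$-block with $|K_n^\beta(u)|\geq m$. Then $\E[X^2]^{1/2}\preceq\E X+m$. In particular, if $\E X\succeq m$ then $\P(X\geq\frac12\E X)\succeq 1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:PZ}]
Split pairs of vertices according to whether they lie in the same cluster. The BK inequality gives $\E X^2\leq(\E X)^2+\E[|K_{\max}|X]$. By Theorem~\ref{thm:tight}, $\E[|K_{\max}|^2]^{1/2}\preceq\E|K_{\max}|\leq m+\E X$. The first claim follows by Cauchy--Schwarz, and the second by Paley--Zygmund.
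\end{proof}

Set $\mu_n=L^{(d+\alpha)n/2}$ if $d<3\alpha$, and $\mu_n=n^{-1/2}L^{(d+\alpha)n/2}$ if $d=3\alpha$. By \eqref{eq:tail} we have $\P(|K|\geq\mu_n)\asymp L^{\alpha n}/\mu_n$ in both cases.

\begin{lemma}\label{lem:critical}
There is a constant $a\in(0,1/2]$ such that $m_n:=\lceil a\mu_n\rceil$ satisfies $p_n(\beta_c,m_n)\succeq L^{\alpha n}/m_n$ for all large $n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:critical}]
By \eqref{eq:tail}, $M(\beta_c,1/\mu_n)\asymp L^{\alpha n}/\mu_n$. Lemma~\ref{lem:exit} therefore gives $f_n(\beta_c,\mu_n)\geq cL^{\alpha n}$. On the other hand, \eqref{eq:tail} also gives, for large $n$,
\[
f_n(\beta_c,\mu_n)\leq\E[|K|\wedge m_n]+\mu_np_n(\beta_c,m_n)\leq C\sqrt a\,L^{\alpha n}+\mu_np_n(\beta_c,m_n).
\]
Choose $a$ so that $C\sqrt a\leq c/2$.
\end{proof}

We fix this sequence $m_n$ and put $\rho_n=L^{\alpha n}/m_n$. Note that $m_n^2\leq L^{(d+\alpha)n}$ for large $n$, and that
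\begin{equation}\label{eq:diverge}
\sum_nm_n^2L^{-(d+\alpha)n}=\infty.
\end{equation}
Since $\alpha<(d+\alpha)/2<d$, there is $\vartheta<1$ such that
\begin{equation}\label{eq:ratio}
L^{\alpha/\vartheta}\leq m_{n+1}/m_n\leq L^d
\end{equation}
for large $n$. In particular $\rho_n$ is eventually decreasing, tends to zero, and satisfies $\rho_{n+1}\asymp\rho_n$.

Call an $n$-block \textbf{rich} at $\beta$ if at least $c_0L^{(d+\alpha)n}/m_n$ of its vertices $u$ satisfy $|K_n^\beta(u)|\geq m_n$. By Lemmas~\ref{lem:PZ} and~\ref{lem:critical} we can fix $c_0>0$ such that
\begin{equation}\label{eq:rich}
\P(\text{a given $n$-block is rich at }\beta)\geq c_0\qquad\text{for all $\beta\geq\beta_c$ and all large $n$}.
\end{equation}
Choose $n_0$ so that all of the statements above hold for $n\geq n_0-2$, and so that $\rho_{n_0}$ is smaller than the probability that the $2\beta_c$-cluster of the origin is infinite.

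The next lemma is a version of the negligibility of mesoscopic clusters from \cite[Section 5.3]{HVol}. It is important that it holds uniformly for supercritical $\beta$.

\begin{lemma}\label{lem:doubling}
We have $m_i\,p_n(\beta,m_i)\succeq f_n(\beta,m_i)$ for every $\beta\geq\beta_c$ and $n_0\leq i<n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:doubling}]
We work with the restriction of $\omega_\beta$ to an $n$-block $\Lambda$, and write $m=m_i$ and $A(u)=K_n^\beta(u)$. Let $Y=\{v\in\Lambda:|K_i^\beta(v)|\geq m\}$. For each $u\in\Lambda$ fix an $i$-block $\Lambda_u$ that lies in the $(i+1)$-block of $u$ but does not contain $u$. For $x,u\in\Lambda$ and $v\in\Lambda_u$, let
\[
E_{x,u,v}=\{|A(x)|<m,\ u\in A(x),\ v\in Y\}.
\]
On this event $A(x)$ is disjoint from $Y$ and the edge $\{u,v\}$ is closed. Opening that edge leaves $Y$ unchanged and makes $|A(x)|\geq m$. The pair $(u,v)$ can be recovered afterwards: it is the only open edge from the cluster of $x$ in $\Lambda\setminus Y$ to $Y$. Hence
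\[
\P(|A(x)|\geq m)\geq\sum_{u\in\Lambda}\sum_{v\in\Lambda_u}\beta J(u-v)\,\P(E_{x,u,v}).
\]
If $\Lambda_u$ is rich then $\sum_{v\in\Lambda_u\cap Y}J(u-v)\succeq 1/m$. Summing over $x$ therefore gives
\[
m\sum_{x\in\Lambda}\P(|A(x)|\geq m)\succeq\sum_{u\in\Lambda}\E\bigl[|A(u)|\one(|A(u)|<m)\one(\Lambda_u\text{ is rich})\bigr].
\]
Both $|A(u)|\wedge m$ and $\one(\Lambda_u\text{ is rich})$ are increasing. By the Harris inequality and \eqref{eq:rich}, each term on the right is at least $c_0\E[|A(u)|\wedge m]-m\P(|A(u)|\geq m)$. Rearranging proves the claim.
\end{proof}

We can now convert a lower bound on the magnetization into a supply of large clusters that is measurable inside a single block.

\begin{prop}\label{prop:supply}
There is a constant $\lambda\in(0,1]$ with the following property. Suppose that $n_0\leq i<n$, $\beta\in[\beta_c,2\beta_c]$, $0<h\leq 1/m_n$, and $M(\beta,h)\geq\rho_i$. Then, with probability at least $c$, a given $n$-block contains at least
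\[
cL^{\lambda(n-i)}L^{(d+\alpha)n}/m_n
\]
vertices $u$ with $|K_n^\beta(u)|\geq m_{n-1}$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:supply}]
We have $L^{-\alpha n}M(\beta,h)\geq L^{-\alpha n}\rho_n\geq h$, so Lemma~\ref{lem:exit} gives $f_n(\beta,L^{\alpha n}/\rho_i)\succeq L^{\alpha n}$. By \eqref{eq:ratio}, $L^{\alpha n}/\rho_i=L^{\alpha(n-i)}m_i\leq m_j$, where $j=i+\lceil\vartheta(n-i)\rceil\leq n$. Thus $f_n(\beta,m_j)\succeq L^{\alpha n}$. For $n_0\leq k<n$, Lemma~\ref{lem:doubling} gives
\[
f_n(\beta,m_k)-f_n(\beta,m_{k-1})\geq(m_k-m_{k-1})\,p_n(\beta,m_k)\geq c\,f_n(\beta,m_{k-1}).
\]
It follows that $f_n(\beta,m_{n-1})\succeq(1+c)^{n-j}L^{\alpha n}\succeq L^{\lambda(n-i)}L^{\alpha n}$ for some $\lambda\in(0,1]$. Another application of Lemma~\ref{lem:doubling} gives $p_n(\beta,m_{n-1})\succeq L^{\lambda(n-i)}\rho_n$, and we conclude by Lemma~\ref{lem:PZ}.
\end{proof}

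\subsection{The volume of the invasion near its starting point}

Let $B_N$ be the union of the $N$-blocks that meet $\{u:\|u\|\leq 2L^N\}$. We next show that the invasion cannot escape from $B_N$ without first accumulating a volume of order $m_N$ there.

\begin{prop}\label{prop:volume}
For each $\eta>0$ there is $\delta\in(0,1)$ such that, for all sufficiently large $N$,
\[
\P\bigl(|I_{\lfloor m_N/\delta\rfloor}(0)\cap B_N|\geq\delta m_N\bigr)\geq 1-\eta.
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:volume}]
By \eqref{eq:tail} there is a constant $c_1\in(0,1]$ such that $h=c_1/m_N$ satisfies $M(\beta_c,h)\leq\rho_N$ for large $N$. By continuity and the choice of $n_0$, we can choose
\[
2\beta_c\geq\beta_{n_0}\geq\cdots\geq\beta_N\geq\beta_c\qquad\text{with}\qquad M(\beta_j,h)=\rho_j.
\]
Take a ghost field of intensity $h$, and let $\sigma$ be the rank of the first invaded vertex that belongs to $\cG$. Then $\P(\sigma>m_N/\delta)\leq e^{1-c_1/\delta}$. It therefore suffices to show that the event
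\[
F=\{|I_\sigma(0)\cap B_N|\leq\delta m_N\}
\]
satisfies $\lim_{\delta\to 0}\limsup_{N\to\infty}\P(F)=0$.

Let $T_j$ be the set of vertices invaded before the invasion first enters a $\beta_j$-cluster that meets $\cG$. Then $T_{n_0}\subseteq\cdots\subseteq T_N\subseteq T_{N+1}:=I_\sigma(0)$. For $j\leq N$ these sets have two further properties.
\begin{enumerate}
\item[(i)] $T_j$ is a union of $\beta_j$-clusters. Indeed, if $T_j$ is non-empty then the lightest edge leaving it enters a new $\beta_j$-cluster, and so has weight greater than $\beta_j$.
\item[(ii)] From the time the invasion contains a vertex outside $T_j$ until time $\sigma$, it crosses only edges of $\omega_{\beta_j}$. Indeed, throughout this period $\omega_{\beta_j}$ contains a path from the invaded set to an uninvaded vertex of $\cG$.
\end{enumerate}
Fix $\eta'>0$.

\medskip
\noindent\emph{Step 1: the sets $T_j$ are small on $F$.} Put $\xi=\alpha/(2d)$. For each $k\geq 1$ let
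\[
n=N-k,\qquad i=n-\lceil\xi k\rceil,\qquad r=\Bigl\lfloor\frac{\lambda\xi k}{2(d+\alpha)}\Bigr\rfloor\leq k,
\]
and consider those $k$ for which $i\geq n_0$. Let $Y_k=\{u\in B_N:|K_n^{\beta_i}(u)|\geq m_{n-1}\}$. This set is determined by the weights of the edges inside $n$-blocks.

Distinct $n$-blocks are independent. Hence, outside an event of probability $CL^{dk}\exp(-cL^{dr})$, every $(n+r)$-block in $B_N$ contains two $n$-blocks satisfying the conclusion of Proposition~\ref{prop:supply} with $\beta=\beta_i$. In that case every $u\in B_N$ satisfies
\[
\sum_{\substack{v\in Y_k\\ v\text{ outside the $n$-block of }u}}J(u-v)\succeq\frac{L^{\lambda\xi k-(d+\alpha)r}}{m_n}\geq\frac{L^{\lambda\xi k/2}}{m_n}.
\]
Let $E_k$ be the event that the invasion visits at least $m_{n-2}$ vertices of $B_N$, and that none of the first $m_{n-2}$ of these belongs to $Y_k$ or is joined to $Y_k$ by an edge of $\omega_{\beta_c}$. Condition on the weights inside $n$-blocks. By (M1), as long as no vertex of $Y_k$ has been invaded, the edges from each newly invaded vertex to the points of $Y_k$ in other $n$-blocks have their original law. Therefore
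\[
\P(E_k)\leq CL^{dk}\exp(-cL^{dr})+\exp(-cL^{\lambda\xi k/2}).
\]
This bound is summable in $k$ and does not depend on $N$. Choose $k_0=k_0(\eta')$ so that $E=\bigcup_{k\geq k_0}E_k$ has probability at most $\eta'$.

Suppose that $E_k$ fails and that $n_0\leq j\leq i$. If $|T_j\cap B_N|\geq m_{n-2}$, then by (i) the set $T_j$ contains a vertex of $Y_k$ together with its whole $\beta_i$-cluster. Thus
\begin{equation}\label{eq:gap}
|T_j\cap B_N|\notin[m_{N-k-2},m_{N-k-1}).
\end{equation}
Now suppose that $F\setminus E$ holds, where $\delta$ is small in terms of $k_0$, so that $|T_j\cap B_N|<m_{N-k_0-1}$ for every $j$. Given $j\leq N$, let $k$ be the largest integer with $k+\lceil\xi k\rceil\leq N-j$. If $k\geq k_0$, we apply \eqref{eq:gap} with each of $k_0,\ldots,k$, and then \eqref{eq:ratio}, to obtain
\[
|T_j\cap B_N|<m_{N-k-2}\preceq m_jL^{d\xi(N-j)}=m_jL^{\alpha(N-j)/2}.
\]
If $k<k_0$ then $N-j\leq 2k_0$, and $|T_j\cap B_N|\leq\delta m_N\leq m_j$. In summary, on $F\setminus E$ we have
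\begin{equation}\label{eq:vj}
|T_j\cap B_N|\leq v_j:=\min\bigl\{\delta m_N,\ Cm_jL^{\alpha(N-j)/2}\bigr\}\qquad\text{for all }n_0\leq j\leq N+1.
\end{equation}

\medskip
\noindent\emph{Step 2: small sets have no usable exit.} The ghost field is independent of the invasion, so $\P(F,\ x_\sigma\in B_N)\leq h\delta m_N\leq\delta$. If $x_\sigma\notin B_N$, then the path from $0$ to $x_\sigma$ in the invasion tree leaves the ball of radius $2L^N$. Writing $\pi=\pi_{L^N}$, its oriented edges then satisfy
\begin{equation}\label{eq:pathsum}
\sum_{(u,v)}\pi(u,v)\geq 1,
\end{equation}
and only edges with $u\in B_N$ contribute. We split this sum according to the least $j$ for which $u\in T_j$. On $F\setminus E$, such a vertex $u$ is among the first $v_j$ invaded vertices of $B_N$.

Suppose first that $j>n_0$. By (ii), the edge $\{u,v\}$ and the rest of the path belong to $\omega_{\beta_{j-1}}$. The rest of the path avoids $u$ and every vertex invaded before $u$. By (M1), applied at the moment $u$ is invaded, an edge and a path to $\cG$ with these properties exist for a given $v$ with conditional probability at most $2\beta_cJ(u-v)\rho_{j-1}$. By \eqref{eq:pi}, the expected contribution of this value of $j$ to \eqref{eq:pathsum}, on $F\setminus E$, is $O(v_jL^{-\alpha N}\rho_{j-1})$.

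For $j=n_0$, choose $\beta^*=\beta^*(\eta')$ so that the $\beta^*$-cluster of the origin is infinite with probability at least $1-\eta'$. On that event every invaded edge has weight at most $\beta^*$. The same argument, ignoring the rest of the path, bounds the expected contribution by $C\beta^*v_{n_0}L^{-\alpha N}$, which tends to zero as $N\to\infty$.

Put $t=N-j$. By \eqref{eq:ratio} and \eqref{eq:vj}, we have $v_jL^{-\alpha N}\rho_{j-1}\preceq L^{-\alpha t}\min\{\delta L^{dt},L^{\alpha t/2}\}$. Markov's inequality now yields
\[
\limsup_{N\to\infty}\P(F)\leq 2\eta'+\delta+C\sum_{t\geq-1}L^{-\alpha t}\min\{\delta L^{dt},L^{\alpha t/2}\}.
\]
The sum tends to zero with $\delta$ by dominated convergence, and $\eta'$ was arbitrary.
\end{proof}

\subsection{Joining two invasions}

The last step has a similar outline to the proof of the hydrodynamic condition in \cite[Section 6.1]{HVol}: two sets that are both large on many scales must eventually be joined by long edges. Here the edges between the two sets have already been examined by the invasions. We therefore connect both invasions to a third, unexplored, cluster.

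\begin{proof}[Proof of Theorem~\ref{thm:long}]
It remains to treat the case $d\leq 3\alpha$. Fix $x,y\in\Gamma$ and let $D=\{I(x)\cap I(y)=\emptyset\}$. By Lemma~\ref{lem:trees} we must show that $\P(D)=0$. Suppose not. Put $\eta=\P(D)/10$ and take $\delta$ from Proposition~\ref{prop:volume}. In this proof constants may depend on $x$, $y$ and $\eta$, but not on $N$, which is large. Write $m=m_N$ and $V=\lfloor m/\delta\rfloor$.

\medskip
\noindent\emph{Step 1: a likely event.} Let $W$ be the union of the $N$-blocks meeting $B_N\cup(x+B_N)\cup(y+B_N)$. For $z\in\{x,y\}$ let $X(z)$ be the set of vertices of $I_V(z)\cap W$ of rank greater than $\delta m/2$. By Proposition~\ref{prop:volume}, $|X(z)|\geq\delta m/2$ with probability at least $1-\eta$.

Let $W'$ be a union of $C_1$ many $N$-blocks disjoint from $W$, chosen so that $W\cup W'$ lies within distance $C_2L^N$ of the origin. A \textbf{piece} is a set of exactly $m$ vertices contained in $K_N^{\beta_c}(a)$ for some $a\in W'$. A cluster of size $k\geq m$ contains at least $k/(2m)$ disjoint pieces. By \eqref{eq:rich} and independence, we can choose $C_1$ so that with probability at least $1-\eta$ there are
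\[
q:=\bigl\lceil 4\delta^{-1}L^{(d+\alpha)N}/m^2\bigr\rceil\asymp L^{(d+\alpha)N}/m^2
\]
disjoint pieces. When this happens, select $q$ disjoint pieces by a rule depending only on the weights inside $N$-blocks, and let $P$ be their union, so that $|P|=qm\geq 4V$. Otherwise let $P=\emptyset$.

Call an edge $e$ between $W$ and $W'$ \textbf{marked} if $J_eU_e\leq\zeta L^{-(d+\alpha)N}$, where $\zeta>0$ is a small constant. All such edges are marked with the same probability $\varpi\asymp\zeta L^{-(d+\alpha)N}$. If $\zeta$ is small enough then marked edges belong to $\omega_{\beta_c}$. We say that the invasion from $z$ \textbf{fires} at time $t\leq V$ if its vertex of rank $t$ lies in $W$ and has a marked edge to $P\setminus I_t(z)$. By (M1), the probability that it ever fires is at most $Vqm\varpi\preceq\zeta$. We fix $\zeta$ so that this probability is at most $\eta$.

Let $\Omega_N$ be the event that $D$ holds, that $|X(x)|,|X(y)|\geq\delta m/2$, that $P\neq\emptyset$, and that neither invasion fires. Then $\P(\Omega_N)\geq\P(D)/2$.

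\medskip
\noindent\emph{Step 2: inserting two edges.} On $\Omega_N$, call a quadruple $(u,u',a,a')$ \textbf{admissible} if $u\in X(x)$, $u'\in X(y)$, and $a,a'$ belong to the same selected piece and not to $I_V(x)\cup I_V(y)$. At least half of $P$ lies outside $I_V(x)\cup I_V(y)$. By Cauchy--Schwarz there are therefore at least $(\delta m/2)^2qm^2/4$ admissible quadruples.

Given an admissible quadruple, resample the weights of $\{u,a\}$ and $\{u',a'\}$, conditioning both edges to be marked. Let $\Omega_N'$ be the set of configurations obtained in this way. The pieces are unchanged. Since $D$ held, no vertex invaded from $x$ before $u$ touches either of the two edges. The invasion from $x$ is therefore unchanged up to and including $u$. It now fires for the first time at $u$, and it does so through the single edge $\{u,a\}$. The same holds for the invasion from $y$, with $u'$ and $a'$. The quadruple can thus be read off from the new configuration, so distinct quadruples give disjoint events. Hence
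\begin{equation}\label{eq:insert}
\P(\Omega_N')\geq\varpi^2\,\E\bigl[\#\{\text{admissible quadruples}\}\one_{\Omega_N}\bigr]\succeq\varpi^2qm^4\asymp m_N^2L^{-(d+\alpha)N}.
\end{equation}

\medskip
\noindent\emph{Step 3: different scales give disjoint events.} Choose $C_3$ such that $L^{N'}>C_2L^N$ and $\delta m_{N'}/2>m_N/\delta$ whenever $N'\geq N+C_3$. Suppose that a configuration belongs to $\Omega_N'\cap\Omega_{N'}'$ for such an $N'$.

Since it belongs to $\Omega_N'$, there are vertices $u\in I_V(x)$ and $u'\in I_V(y)$ joined by a path of $\omega_{\beta_c}$ that stays within distance $C_2L^N$ of the origin. Since it belongs to $\Omega_{N'}'$, it was obtained from a configuration in $D$ by changing two edges. Each of these edges has an endpoint at distance more than $L^{N'}$ from the origin, so neither lies on the path. Moreover, the change did not affect the first $V$ vertices of either invasion. In the configuration belonging to $D$, therefore, $I(x)$ and $I(y)$ meet the same critical cluster. This is impossible, because both sets are unions of critical clusters.

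It follows that the sum of $\P(\Omega_N')$ over all large $N$ is at most $C_3$. This contradicts \eqref{eq:insert} and \eqref{eq:diverge}.
\end{proof}

\section{Closing remarks and open problems}\label{sec:closing}

\subsection{Short-range models in low dimensions}

Theorem~\ref{thm:criterion} reduces the nearest-neighbour problem for $7\leq d\leq 10$ to a two-point estimate weaker than the expected one. Our proof of connectivity, on the other hand, uses long edges in an essential way: they land at points that are independent of the nearby configuration.

\begin{problem}
Prove that the nearest-neighbour minimal spanning forest of $\Z^d$ is connected for $3\leq d\leq 6$.
\end{problem}

\subsection{The size of the trees}

Jackson and Read \cite{JR} predict that the trees are six-dimensional when $d>6$. The analogous dimension for long-range models is $3\alpha$.

\begin{problem}
In the setting of Theorem~\ref{thm:long} with $d>3\alpha$, show that $x$ and $y$ lie in the same tree with probability of order $\|x-y\|^{3\alpha-d}$.
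\end{problem}

\subsection{Scaling limits}

Our arguments use only estimates up to constants. They do not address the conjecture of \cite{HVol} that, for $d<3\alpha$, the critical cluster volumes converge to a fixed point of the renormalization map. Theorem~\ref{thm:long} suggests that a near-critical version of such a limit should carry a single continuum spanning tree.

\begin{problem}
Construct the scaling limit of the minimal spanning tree of $\bbH^d_L$ for $d<3\alpha$.
\end{problem}

\end{document}
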